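\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{problem}{Problem}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The endpoint of lacunary differentiation]{The endpoint of differentiation in lacunary directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the class of functions differentiated by the planar rectangles with slopes $2^{-k}$, $k\ge 1$. Nagel, Stein and Wainger proved that this basis differentiates $L^p$ for all $p>1$, and Str\"omberg showed that one cannot go beyond $L(\log L)^2$. We prove that $L(\log L)^2$ is attained. More generally, if $\Omega$ is a lacunary set of slopes of order $D$, then the maximal operator over all rectangles with slopes in $\Omega$ satisfies
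\[
|\{M_\Omega f>\lambda\}|\le C\int_{\R^2}\frac{|f|}{\lambda}\log^{D+1}\Big(e+\frac{|f|}{\lambda}\Big).
\]
The exponent is optimal for every $D$. For the standard sets of order $D$ this gives the exact order of the Tauberian constants and of the $L^p$ norms, and verifies the halo conjecture. We then show that for slopes $\{2^{-k}:k\in K\}$ the endpoint is governed by the additive structure of $K$. Every number in $[1,2]$ occurs as the critical power of the logarithm, and the slopes $2^{-2^n}$ give exactly $L\log L\log\log L$.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the problem of finding the largest class of functions whose integrals are differentiated by a given density basis. We first fix the terminology. Let $\B$ be a collection of bounded open sets in $\R^2$ that is invariant under translations and dilations. It \emph{differentiates} $f$ if, for almost every $z$, the averages of $f$ over the sets $R\in\B$ containing $z$ tend to $f(z)$ as $\operatorname{diam}R\to0$. It is a \emph{density basis} if it differentiates all characteristic functions. Its maximal operator and its \emph{Tauberian constants} are
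\[
M_\B f(z)\coloneqq\sup_{z\in R\in\B}\frac1{|R|}\int_R|f|,\qquad
C_\B(\alpha)\coloneqq\sup_{0<|E|<\infty}\frac{|\{M_\B\chi_E>\alpha\}|}{|E|}.
\]
Let $\Phi$ be nondecreasing, with $\Phi(0)=0$ and $\Phi(t)\gtrsim t$ for $t\ge1$. We write $\Phi(L)$ for the class of $f$ such that $\Phi(|f|)$ is locally integrable. The basis differentiates \emph{exactly} $\Phi(L)$ if it differentiates this class, but no class $\Psi(L)$ with $\Psi=o(\Phi)$ at infinity.

Busemann and Feller \cite{BF} proved that $\B$ is a density basis precisely when $C_\B(\alpha)$ is finite for all $0<\alpha<1$. Hagelstein and Parissis \cite{HP} found the corresponding criterion for bases that are only translation invariant. Once the Tauberian constants are known to be finite, one wants to know how fast they grow as $\alpha\to0$, and which classes $\Phi(L)$ are differentiated. The halo conjecture predicts that these two questions have the same answer, with $\Phi(t)=C_\B(1/t)$ for large $t$; see \cite{Gu,Hag}. The model case is the basis of rectangles parallel to the axes, which differentiates exactly $L\log L$. The positive half of this statement is the theorem of Jessen, Marcinkiewicz and Zygmund \cite{JMZ,Gu}: the strong maximal operator satisfies
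\begin{equation}\label{e.jmz}
|\{M_Sf>\lambda\}|\le C\int_{\R^2}\frac{|f|}\lambda\log\Big(e+\frac{|f|}\lambda\Big).
\end{equation}

Given a nonempty set $\Omega\subset[-1,1]$, let $\B_\Omega$ consist of the open rectangles having a side with slope in $\Omega$, and write $M_\Omega$ and $C_\Omega$ for $M_{\B_\Omega}$ and $C_{\B_\Omega}$. For $\Omega=\{2^{-k}:k\ge1\}$, this basis was shown to differentiate $L^p$ by Str\"omberg \cite{Str} for $p>2$, by C\'ordoba and R.~Fefferman \cite{CF} for $p\ge2$, and by Nagel, Stein and Wainger \cite{NSW} for $p>1$. Sj\"ogren and Sj\"olin \cite{SS} extended the last result to lacunary sets of finite order. In the other direction, Str\"omberg observed in 1977 that differentiation fails in $\Psi(L)$ if $\Psi(t)=o(t\log^2t)$. Specially constructed subbases that differentiate exactly a prescribed class were found by Stokolos \cite{Sto89} and by D'Aniello, Moonens and Rosenblatt \cite{DMR}. For the full basis, the bootstrapping argument of \cite{NSW}, in the form due to Christ (see \cite{Car}), can be made to yield some power of the logarithm. To our knowledge, no estimate matching Str\"omberg's example has been available. We prove one here, for every order of lacunarity.

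Fix an integer $A\ge1$. A set is \emph{lacunary of order $0$} if it has at most one point. For $D\ge1$, a set $\Omega$ is \emph{lacunary of order $D$} if there is $c\in\R$ such that each of the sets
\[
\{\theta\in\Omega:2^{-k}\le|\theta-c|<2^{1-k}\},\qquad k\in\Z,
\]
is a union of at most $A$ lacunary sets of order $D-1$. The property passes to subsets. Lacunary sequences have order $1$, and the standard example of order $D$ is
\[
\Omega_D\coloneqq\{2^{-k_1}+\dots+2^{-k_D}:1\le k_1<\dots<k_D\}.
\]

\begin{thm}\label{t.main}
Let $\Omega\subset[-1,1]$ be lacunary of order $D$. Then, for all $\lambda>0$,
\begin{equation}\label{e.main}
|\{M_\Omega f>\lambda\}|\le C_{A,D}\int_{\R^2}\frac{|f|}\lambda\log^{D+1}\Big(e+\frac{|f|}\lambda\Big).
\end{equation}
Suppose in addition that, for every $n\ge1$, the set $\Omega$ contains $\gtrsim n^D$ points at mutual distance at least $2^{-n}$, as $\Omega_D$ does. Then $\B_\Omega$ differentiates exactly $L(\log L)^{D+1}$, and for $0<\alpha\le\frac12$ and $1<p\le2$,
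\[
C_\Omega(\alpha)\approx\frac1\alpha\log^{D+1}\frac1\alpha,\qquad
\|M_\Omega\|_{L^p\to L^p}\approx(p-1)^{-D-2}.
\]
\end{thm}

In particular, the basis of Nagel, Stein and Wainger differentiates exactly $L(\log L)^2$, and the halo conjecture holds for each $\B_{\Omega_D}$.

We remark that \eqref{e.main} covers every density basis of the form $\B_\Omega$. Indeed, by the work of Bateman \cite{Bat}, as corrected by Kroc, Lee and Pramanik \cite{KLP}, a set of slopes admits Kakeya-type sets unless its dyadic tree has finite splitting number. A tree with splitting number $D$ has a ray off which all subtrees have smaller splitting number, so the set is then lacunary of order $D$ in our sense. This remark is not used below.

For a sparser sequence one might expect the endpoint to depend on the speed of convergence. It depends instead on arithmetic. Given a nonempty set $K$ of positive integers and a real number $N\ge1$, set
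\[
R_K(N)\coloneqq\max_{S\subset\Z,\ \#S\le N}\#\{(a,b)\in S\times S:b-a\in K\},\qquad W_K(N)\coloneqq N+R_K(N).
\]

\begin{thm}\label{t.arith}
Let $\Omega=\{2^{-k}:k\in K\}$. Then, for all $\lambda>0$,
\begin{equation}\label{e.arith}
|\{M_\Omega f>\lambda\}|\le C\int_{\R^2}\frac{|f|}\lambda\,W_K\Big(\log\Big(e+\frac{|f|}\lambda\Big)\Big).
\end{equation}
Moreover, for all sufficiently small $\alpha$,
\begin{equation}\label{e.arith2}
\frac{W_K(\log\frac1\alpha)}{\alpha\,(\log\log\frac1\alpha)^3}\lesssim C_\Omega(\alpha)\lesssim\frac{W_K(\log\frac1\alpha)}{\alpha}.
\end{equation}
The constants do not depend on $K$.
\end{thm}

Although the two sides of \eqref{e.arith2} differ by a power of $\log\log\frac1\alpha$, they determine the critical power of the logarithm for every $K$.

As in \cite{NSW}, we compare each direction with a simpler one, and the difference lives on a cone in frequency. The new point is to measure this difference by a quantity of the form $\int w^2/(1+u)$, where $w$ is an oscillating average of $f$ and $u$ is the corresponding positive average. Like the Fisher information, this quantity is jointly convex, so it decreases under averaging in any direction. This removes the need for vector-valued maximal inequalities, and each order of lacunarity costs just one logarithm. Related expressions are familiar from the classical treatment of the $g$-function for $p<2$ \cite[Chapter IV]{Stein}, and the device of retaining only the good rectangles in a square function comes from product Hardy space theory \cite{GS}.

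Section 2 contains the proof of Theorem \ref{t.main}, and Section 3 that of Theorem \ref{t.arith}. In Section 4 we work out examples and state some open problems. Apart from textbook facts, the only result we use without proof is \eqref{e.jmz}. Implicit constants in Section 2 may depend on $A$ and $D$.

\section{Proof of Theorem 1}

We divide the proof into several lemmas. The first three attach an energy to each direction and bound the total energy. The next two show that the energy of a direction controls its contribution to the level set. The last two deal with sufficiency and necessity.

We begin on the line. Let $\E_m$ be the conditional expectation onto dyadic intervals of length $2^{-m}$, and let $\Delta_m=\E_{m+1}-\E_m$.

\begin{lem}[Square functions]\label{l.square}
Let $w\in L^2(\R)$ be real, let $u\ge0$ be bounded, and let $\lambda>0$. Then
\begin{align}
\sum_m\int\frac1{\lambda+\E_mu}\Big(\Delta_mw-\frac{\Delta_mu}{\lambda+\E_mu}\,\E_mw\Big)^2&\le\int\frac{w^2}{\lambda+u},\label{e.s1}\\
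\sum_m\int\frac{\lambda^2(\Delta_mw)^2}{(\lambda+\E_mu)^3}&\le32\int\frac{w^2}{\lambda+u}.\label{e.s2}
\end{align}
If $u\le2^N\lambda$ for an integer $N\ge1$, then also
\begin{equation}\label{e.s3}
\sum_m\int\frac{(\Delta_mw)^2}{\lambda+\E_mu}\lesssim N\int\frac{w^2}{\lambda+u}.
\end{equation}
\end{lem}

\begin{proof}
For real $a,s,t$ and $v>|t|$ we have
\[
\frac12\Big(\frac{(a+s)^2}{v+t}+\frac{(a-s)^2}{v-t}\Big)-\frac{a^2}v=\frac{v}{v^2-t^2}\Big(s-\frac{ta}v\Big)^2\ge\frac1v\Big(s-\frac{ta}v\Big)^2.
\]
Hence the $m$th term of \eqref{e.s1} is at most $I_{m+1}-I_m$, where $I_m=\int(\E_mw)^2/(\lambda+\E_mu)$. The Cauchy--Schwarz inequality gives $0\le I_m\le\int w^2/(\lambda+u)$, and \eqref{e.s1} follows.

For $i=1,2$ put $v_i=i\lambda+\E_mu$ and $X_i=\Delta_mw-\Delta_mu\,\E_mw/v_i$. Then $\lambda\Delta_mw=v_2X_2-v_1X_1$ and $v_2\le2v_1$, so
\[
\frac{\lambda^2(\Delta_mw)^2}{v_1^3}\le16\Big(\frac{X_1^2}{v_1}+\frac{X_2^2}{v_2}\Big).
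\]
Using \eqref{e.s1} with $\lambda$ and with $2\lambda$ gives \eqref{e.s2}. Finally, add the inequalities \eqref{e.s2} for the parameters $2^n\lambda$, $0\le n\le N$. At each point one of these parameters is comparable to $\lambda+\E_mu$, and we obtain \eqref{e.s3}.
\end{proof}

We need a translation invariant version. For a nonzero vector $v\in\R^2$, define
\[
P^v_mg(z)\coloneqq\int_{-1}^1g(z-2^{-m}sv)(1-|s|)\,ds,\qquad Q^v_m\coloneqq P^v_{m+1}-P^v_m.
\]
With the convention $\widehat g(\xi,\eta)=\int e^{-i(x\xi+y\eta)}g$, the multiplier of $Q_m^v$ is $q(2^{-m}v\cdot(\xi,\eta))$, where
\[
q(t)=\frac{\sin^4(t/4)}{(t/4)^2}.
\]
Note that $q(t)>0$ for $0<|t|<4\pi$. On each line parallel to $v$, the operators $P_m^v$ and $Q_m^v$ with $m\ge m_0$ are the averages of $\E_m$ and $\Delta_m$ over the translates of the dyadic grid by $t\in[0,2^{-m_0}]$. Let now $w\in L^2(\R^2)$ be real and let $u\ge0$ be bounded. Since $(w,u)\mapsto w^2/(\lambda+u)$ is convex, \eqref{e.s3} implies
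\begin{equation}\label{e.s4}
\sum_m\int_{\R^2}\frac{(Q^v_mw)^2}{\lambda+P^v_mu}\lesssim N\int_{\R^2}\frac{w^2}{\lambda+u}\qquad\text{if }u\le2^N\lambda.
\end{equation}
Since $\E_mu\le4P^v_{m-1}u$ for every translate of the grid, \eqref{e.s2} implies
\begin{equation}\label{e.s5}
\sum_m\int_{\R^2}\frac{(Q^v_mw)^2}{(1+\lambda^{-1}P^v_{m-1}u)^3}\lesssim\lambda\int_{\R^2}\frac{w^2}{\lambda+u}.
\end{equation}

Next we organize the slopes. An \emph{admissible tree} is a rooted tree of depth at most $D$ whose vertex set $T$ is a finite subset of $[-1,1]$. Each vertex $\theta$ other than the root has a parent $\theta^-$ and carries an integer $k(\theta)$. We require that each vertex have at most $4A$ children with any given value of $k$, and that
\begin{equation}\label{e.tree}
2^{-k(\theta)}\le|\theta'-\theta^-|<2^{1-k(\theta)}\quad\text{whenever $\theta'$ is $\theta$ or a descendant of $\theta$.}
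\end{equation}

\begin{lem}[Trees]\label{l.tree}
Every nonempty finite lacunary set $\Omega\subset[-1,1]$ of order $D$ is the vertex set of an admissible tree.
\end{lem}

\begin{proof}
We use induction on $D$, the case $D=0$ being trivial. Let $c$ be as in the definition, and take as the root a point $\theta_0\in\Omega$ nearest to $c$. Fix $k$, and put $\mu=\max(|\theta_0-c|,2^{-k-1})$. If $\theta\in\Omega$ and $2^{-k}\le|\theta-\theta_0|<2^{1-k}$, then $\mu\le|\theta-c|\le5\mu$. The set of these $\theta$ is therefore a disjoint union of at most $4A$ nonempty lacunary sets of order $D-1$. Attach the trees of these sets to $\theta_0$, and give their roots the integer $k$.
\end{proof}

Fix an admissible tree $T$ with root $\theta_0$. Until Lemma \ref{l.suff}, the function $f$ is nonnegative, bounded and compactly supported. For $j\in\Z$ put $u_{\theta_0,j}=P_j^{(0,1)}f$ and $w_{\theta_0,j}=Q_j^{(0,1)}f$, and define recursively
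\[
u_{\theta,j}\coloneqq P^{(1,\theta^-)}_{j-k(\theta)}\,u_{\theta^-,j},\qquad
w_{\theta,j}\coloneqq Q^{(1,\theta^-)}_{j-k(\theta)}\,w_{\theta^-,j}.
\]
For $\eps>0$, the \emph{energy} of $f$ at $\theta$ is
\[
\En_\theta(f;\eps)\coloneqq\sum_{j\in\Z}\int_{\R^2}\frac{w_{\theta,j}^2}{\eps+u_{\theta,j}}.
\]

\begin{lem}[Total energy]\label{l.energy}
If $N\ge1$ is an integer and $f\le2^N\eps$, then
\[
\sum_{\theta\in T}\En_\theta(f;\eps)\lesssim N^{D+1}\|f\|_1.
\]
\end{lem}

\begin{proof}
By \eqref{e.s4} with $w=u=f$, the root has energy $\lesssim N\|f\|_1$. All the functions $u_{\theta,j}$ are at most $2^N\eps$. Thus, for each $\theta$, another application of \eqref{e.s4} gives
\[
\sum_{\theta'\text{ child of }\theta}\En_{\theta'}(f;\eps)\le4A\sum_j\sum_m\int\frac{(Q_m^{(1,\theta)}w_{\theta,j})^2}{\eps+P_m^{(1,\theta)}u_{\theta,j}}\lesssim N\En_\theta(f;\eps).
\]
The lemma follows because $T$ has depth at most $D$.
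\end{proof}

The following lemma is a localized two-parameter inequality of Cotlar type. For a function $\kappa$ on $\R$ we write $\kappa_m(s)=2^m\kappa(2^ms)$. We fix an even Schwartz function $\phi\ge0$ with $\int\phi=1$, such that $\phi>0$ on $[-1,1]$ and $\widehat\phi$ is supported in $[-1,1]$.

\begin{lem}[Maximal truncations]\label{l.trunc}
Let $\kappa,\sigma$ be Schwartz functions on $\R$ of mean zero. For a family $c=(c_{m,j})_{m,j\in\Z}$ in $L^2(\R^2)$, put
\[
T^*c\coloneqq\sup_{I,J}\Big|\sum_{m\in I}\sum_{j\in J}(\kappa_m\otimes\sigma_j)*c_{m,j}\Big|,
\]
where $I,J$ run over the finite intervals of $\Z$. Let $U\subset\R^2$ be measurable, and let $\omega_{m,j}$ be positive measurable functions such that
\[
\omega_{m,j}(z+(s,t))\le(1+2^m|s|)^9(1+2^j|t|)^9\qquad(z\in U,\ s,t\in\R).
\]
Then, for a fixed Schwartz norm $\|\cdot\|$,
\[
\|T^*c\|_{L^2(U)}\lesssim\|\kappa\|\,\|\sigma\|\Big(\sum_{m,j}\int\frac{|c_{m,j}|^2}{\omega_{m,j}}\Big)^{1/2}.
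\]
\end{lem}

\begin{proof}
We may assume that only finitely many $c_{m,j}$ are nonzero. Suppose first that $U=\R^2$ and $\omega_{m,j}=1$. It suffices to treat sums over $m\le a$, $j\le b$. Write
\[
\mathbf 1_{m\le a}\,\kappa_m=\phi_a*\kappa_m+e_{a,m}.
\]
Using $\int\phi=1$ when $m\le a$ and $\int\kappa=0$ when $m>a$, we get
\[
|e_{a,m}(s)|\lesssim2^{-|a-m|}\,2^n(1+2^n|s|)^{-2},\qquad n=\min(a,m).
\]
Decompose $\mathbf 1_{j\le b}\,\sigma_j$ in the same way and expand the product. If $M_x,M_y$ are the Hardy--Littlewood operators in the two variables, the truncated sums are bounded by a constant times
\[
M_xM_y\Big(\Big|\sum_{m,j}(\kappa_m\otimes\sigma_j)*c_{m,j}\Big|+\sup_j\Big|\sum_m\kappa_m*_xc_{m,j}\Big|+\sup_m\Big|\sum_j\sigma_j*_yc_{m,j}\Big|+\sup_{m,j}|c_{m,j}|\Big).
\]
Replace the suprema by $\ell^2$ norms. Since $\sum_m|\widehat\kappa(2^{-m}\xi)|^2\lesssim1$, and likewise for $\sigma$, Plancherel's theorem and the Cauchy--Schwarz inequality bound the $L^2$ norm of each term by $C(\sum\|c_{m,j}\|_2^2)^{1/2}$.

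In the general case, cut the Schwartz primitive of $\kappa$ by a smooth dyadic partition of unity and differentiate. This gives $\kappa=\sum_{n\ge0}\kappa^{(n)}$, where $\kappa^{(n)}$ has mean zero, is supported in $[-2^n,2^n]$, and has size $O(2^{-5n})$ in the Schwartz norm needed above. Do the same for $\sigma$. On $U$, the operator with kernels $\kappa^{(n)},\sigma^{(n')}$ only uses the values of $c_{m,j}$ on the set where $\omega_{m,j}\le2^{9(n+n'+2)}$. By the first case, its contribution to the $L^2(U)$ norm is
\[
\lesssim2^{-5(n+n')}\,2^{9(n+n')/2}\Big(\sum_{m,j}\int\frac{|c_{m,j}|^2}{\omega_{m,j}}\Big)^{1/2}.
\]
This is summable in $n$ and $n'$.
\end{proof}

It is convenient to replace rectangles by parallelograms. Set
\[
\M_\theta f(z)\coloneqq\sup_{r,h>0}\frac1{4rh}\int_{-r}^r\int_{-h}^hf\big(z+s(1,\theta)+t(0,1)\big)\,dt\,ds.
\]
The next lemma is the heart of the proof. Although $\M_\theta$ is a two-parameter maximal operator, no logarithm is lost.

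\begin{lem}[One new direction]\label{l.one}
There is a constant $C_0\ge1$ such that, for every $\theta\in T\setminus\{\theta_0\}$ and every $\lambda\ge1$,
\[
|\{\M_\theta f>C_0\lambda,\ \M_{\theta^-}f\le\lambda\}|\lesssim\lambda^{-1}\En_\theta(f;1).
\]
\end{lem}

\begin{proof}
\emph{Step 1: normalization.} Let $\theta_0,\theta_1,\dots,\theta_d=\theta$ be the path from the root, and put $k_i=k(\theta_i)$. For $1\le i<d$, both $\theta_{d-1}$ and $\theta_d$ lie at distance less than $2^{1-k_i}$ from $\theta_{i-1}$. Hence $2^{-k_d}<2^{2-k_i}$, and so $k_i\le k_d+1$ for $1\le i\le d$. We take coordinates $(x,y)$ with respect to the basis $2^{k_d}(1,\theta)$, $(0,1)$. The Jacobian affects both sides of the desired inequality equally. The vector $2^{k_i}(1,\theta_{i-1})$ becomes
\[
(s_i,t_i)=\big(2^{k_i-k_d},\,2^{k_i}(\theta_{i-1}-\theta)\big),\qquad 0<s_i\le2,\quad1\le|t_i|<2,
\]
by \eqref{e.tree}. The operator $\M_\theta$ becomes the centered strong maximal operator, which we denote by $\M$. Let $\M'$ be the centered maximal operator over those axis-parallel rectangles whose height is at least their width. Since $s_d=1$, we have $\M'f\le3\M_{\theta^-}f$.

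Write $u_j,w_j,\En$ for $u_{\theta,j},w_{\theta,j},\En_\theta(f;1)$ in the new coordinates. Then $u_j$ is the convolution of $f$ with a probability measure supported in $|z|\lesssim2^{-j}$, and
\[
\widehat{w_j}(\xi,\eta)=\mu(2^{-j}\xi,2^{-j}\eta)\widehat f(\xi,\eta),\qquad\mu(\xi,\eta)=q(\eta)\prod_{i=1}^dq(s_i\xi+t_i\eta).
\]
If $|\xi|\le\frac18$ and $\frac12\le|\eta|\le2$, then $\frac14\le|s_i\xi+t_i\eta|\le5$, and hence $\mu(\xi,\eta)\gtrsim1$.

\emph{Step 2: the coefficients.} Choose smooth, real, even functions $\zeta$ and $\psi$ as follows. The function $\zeta$ is supported in $[-\frac18,\frac18]$ and equals $1$ on $[-\frac1{16},\frac1{16}]$. The function $\psi$ is supported in $\frac12\le|\eta|\le2$, and $\sum_j\psi(2^{-j}\eta)=1$ for $\eta\ne0$. Define Schwartz functions $g_j$ by
\[
\widehat{g_j}(\xi,\eta)=\zeta(2^{-j}\xi)\psi(2^{-j}\eta)\widehat f(\xi,\eta),
\]
and consider the probability densities
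\[
\rho_{m,j}(x,y)=2^{m+j}(1+2^m|x|)^{-3}(1+2^j|y|)^{-3}.
\]
The function $\zeta(\xi)\psi(\eta)/\mu(\xi,\eta)$ is smooth and compactly supported, with uniform bounds. Thus $|g_j|\lesssim\rho_{j,j}*|w_j|$, and the Cauchy--Schwarz inequality gives
\[
g_j^2\lesssim\Big(\rho_{j,j}*\frac{w_j^2}{1+u_j}\Big)(1+\rho_{j,j}*u_j).
\]
Since $\rho_{j,j}*u_j\lesssim\rho_{j,j}*f$, we conclude that
\begin{equation}\label{e.g}
\sum_j\int\frac{g_j^2}{1+\rho_{j,j}*f}\lesssim\En.
\end{equation}
Put $c_{m,j}=Q^{(1,0)}_mg_j$ for $m\le j$, and $c_{m,j}=0$ for $m>j$. For $m\le j$ we have $P^{(1,0)}_{m-1}\rho_{j,j}\lesssim\rho_{m,j}$. Therefore \eqref{e.s5} and \eqref{e.g} give, for every $\Lambda\ge1$,
\begin{equation}\label{e.c}
\sum_{m,j}\int\frac{c_{m,j}^2}{(1+\Lambda^{-1}\rho_{m,j}*f)^3}\lesssim\Lambda\En.
\end{equation}
Now let $\Lambda\ge C_0\lambda$ and
\[
U\coloneqq\{\Lambda<\M f\le2\Lambda,\ \M'f\le3\lambda\}.
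\]
For $z\in U$ we have $\rho_{m,j}*f(z)\lesssim\M f(z)\le2\Lambda$, and so
\[
\rho_{m,j}*f(z+(s,t))\lesssim\Lambda(1+2^m|s|)^3(1+2^j|t|)^3.
\]
Up to a constant factor, the denominators in \eqref{e.c} thus satisfy the hypothesis of Lemma \ref{l.trunc} on $U$.

\emph{Step 3: reconstruction.} Let $z\in U$. There are integers $a,b$ with $(\phi_a\otimes\phi_b)*f(z)\gtrsim\Lambda$. If $j\ge a+4$, then $\zeta(2^{-j}\xi)=1$ on the support of $\widehat{\phi_a}$. Hence
\begin{equation}\label{e.split}
(\phi_a\otimes\phi_b)*f=\big(\phi_a\otimes(\phi_b*\tau_a)\big)*f+\sum_{j\ge a+4}(\phi_a\otimes\phi_b)*g_j,
\end{equation}
where $\widehat\tau(\eta)=1-\sum_{j\ge4}\psi(2^{-j}\eta)$, and the sum has finitely many nonzero terms. The function $\phi_b*\tau_a$ is dominated by a rapidly decreasing bump of width $\max(2^{-a},2^{-b})$ and bounded integral. The first term on the right is therefore $O(\M'f(z))=O(\lambda)$. If $C_0$ is large enough, the sum in \eqref{e.split} is $\gtrsim\Lambda$ at $z$.

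Choose a smooth function $\widetilde\psi$ supported in $\frac14\le|\eta|\le4$ and equal to $1$ on the support of $\psi$. For $l\in\Z$ define
\[
\gamma_l(\xi)=\widehat\phi(2^{-l}\xi)-\widehat\phi(2^{1-l}\xi),\qquad\widehat{\kappa^l}=\gamma_l\psi/q,\qquad\widehat{\sigma^l}=\gamma_l\widetilde\psi.
\]
The functions $\kappa^l,\sigma^l$ have mean zero, vanish for $l<-2$, and are $O(2^{-l})$ in every Schwartz norm. By telescoping,
\[
\widehat\phi(2^{-a}\xi)=\sum_{l\ge-2}\ \sum_{m\le a-l}\widehat{\kappa^l}(2^{-m}\xi)\,q(2^{-m}\xi),\qquad
\widehat\phi(2^{-b}\eta)=\sum_{-2\le l'\le b-j}\widehat{\sigma^{l'}}(2^{-j}\eta).
\]
The first identity holds for $\xi\ne0$, with absolute and bounded convergence, and the second holds on the support of $\widehat{g_j}$. Since $m\le a+2<j$ in all the resulting terms, the sum in \eqref{e.split} equals
\[
\sum_{l,l'\ge-2}\ \sum_{m\le a-l}\ \sum_{a+4\le j\le b-l'}(\kappa^l_m\otimes\sigma^{l'}_j)*c_{m,j}.
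\]
It follows that $\Lambda\lesssim\sum_{l,l'}T^*_{l,l'}c$ on $U$, where $T^*_{l,l'}$ is the operator of Lemma \ref{l.trunc} with kernels $\kappa^l,\sigma^{l'}$. That lemma and \eqref{e.c} give
\[
\Lambda|U|^{1/2}\lesssim\sum_{l,l'\ge-2}2^{-l-l'}(\Lambda\En)^{1/2},
\]
so $|U|\lesssim\En/\Lambda$. Summing over $\Lambda=2^nC_0\lambda$, $n\ge0$, completes the proof.
\end{proof}

We state the resulting weak type estimate in a form that also serves for Theorem \ref{t.arith}.

\begin{lem}[Sufficiency]\label{l.suff}
Let $G$ be nondecreasing on $[1,\infty)$, with $G(N)\ge N$ and $G(2N)\lesssim G(N)$. Suppose that the admissible tree $T$ satisfies
\begin{equation}\label{e.hyp}
\sum_{\theta\ne\theta_0}\En_\theta(f;\eps)\lesssim G(N)\|f\|_1
\end{equation}
for all $\eps>0$, all integers $N\ge1$, and all compactly supported $f$ with $0\le f\le2^N\eps$. Then, for every measurable $f$ and every $\lambda>0$,
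\[
|\{M_Tf>\lambda\}|\lesssim\int\frac{|f|}\lambda\,G\Big(\log\Big(e+\frac{|f|}\lambda\Big)\Big).
\]
\end{lem}

\begin{proof}
By monotone convergence, we may take $f$ nonnegative, bounded and compactly supported. Let $f_0$ be the restriction of $f$ to $\{f\le2\}$, and let $f_n$, $n\ge1$, be its restriction to $\{2^{2^{n-1}}<f\le2^{2^n}\}$. Put $\eps_n=2^{-n-1}$ and $N_n=2^n+n+1$. Then $f_n\le2^{N_n}\eps_n$, and $N_n\lesssim\log(e+f)$ wherever $f_n\ne0$. The functions $u_{\theta,j}$ and $w_{\theta,j}$ are linear in $f$, and $\sum\eps_n=1$. So the Cauchy--Schwarz inequality gives $\En_\theta(f;1)\le\sum_n\En_\theta(f_n;\eps_n)$, and \eqref{e.hyp} yields
\[
\sum_{\theta\ne\theta_0}\En_\theta(f;1)\lesssim\int f\,G(\log(e+f)).
\]
Let $d(\theta)$ be the depth of $\theta$. By following the path from the root to a vertex, we see that
\[
\Big\{\max_{\theta\in T}\M_\theta f>C_0^D\Big\}\subset\{\M_{\theta_0}f>1\}\cup\bigcup_{\theta\ne\theta_0}\big\{\M_\theta f>C_0^{d(\theta)},\ \M_{\theta^-}f\le C_0^{d(\theta)-1}\big\}.
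\]
By \eqref{e.jmz}, applied after a shear, and Lemma \ref{l.one}, this set has measure $\lesssim\int f\,G(\log(e+f))$.

If a rectangle contains $z$ and its longer side has slope $\theta\in[-1,1]$, then the average of $f$ over it is $\lesssim\M_\theta f(z)$. Rectangles whose shorter side has slope $\theta$ reduce to these by a rotation through a right angle. Replacing $f$ by a constant multiple of $f/\lambda$ finishes the proof.
\end{proof}

The lower bounds needed for Theorem \ref{t.main} are classical in nature. The first is the usual test on a disc, and the second is a Borel--Cantelli argument of the kind used in \cite{HP}.

\begin{lem}[Necessity]\label{l.nec}
Let $\Omega\subset[-1,1]$ be nonempty, and let $B$ be the unit disc.
\begin{enumerate}
\item[(i)] If $n\ge1$ and $\Omega$ contains $\nu$ points at mutual distance at least $2^{-n}$, then $M_\Omega\chi_B\gtrsim2^{-4n}$ on a set of measure at least $2^{4n}n\nu$.
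\item[(ii)] If $\B_\Omega$ differentiates $\Phi(L)$, then $C_\Omega(1/t)=O(\Phi(t))$ as $t\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
For each of the $\nu$ slopes $\theta$, consider the region
\[
\{(x,y):2^{3n}\le x\le2^{4n},\ |y-\theta x|<2^{4n}/x\}.
\]
These regions are disjoint, and each has area at least $2^{4n}n$. Each of their points lies, together with $B$, in a rectangle of slope $\theta$ and area $O(2^{4n})$. This proves (i).

Suppose that the conclusion of (ii) fails. Then there are $t_n\to\infty$, sets $E_n$, and finite unions $H_n$ of rectangles of $\B_\Omega$, such that $E_n$ has density greater than $1/t_n$ in each of these rectangles and $|H_n|>4^n\Phi(t_n)|E_n|$. After a homothety, $0\in H_n$ and $\operatorname{diam}H_n<1/n$. Translate the pair $(E_n,H_n)$ by $\lceil1/|H_n|\rceil$ random vectors, all independent and uniform in $[-1,2]^2$. By the Borel--Cantelli lemma, for some choice of these vectors almost every point of $[0,1]^2$ lies in a translate of $H_n$ for infinitely many $n$. Let $f$ be the supremum of the corresponding translates of $t_n\chi_{E_n}$ with $n\ge n_0$. Then $\int\Phi(f)\le2\sum4^{-n}$, and $|\{f\ne0\}|<1$ if $n_0$ is large. Yet almost every point of $[0,1]^2$ lies in arbitrarily small rectangles of $\B_\Omega$ on which the average of $f$ exceeds $1$. So $\B_\Omega$ does not differentiate $f$.
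\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
A level set of $M_\Omega f$ is a union of open rectangles, and countably many of them suffice. It is therefore enough to prove \eqref{e.main} for finite $\Omega$, where it follows from Lemmas \ref{l.tree}, \ref{l.energy} and \ref{l.suff} with $G(N)=N^{D+1}$. The usual approximation by continuous functions then shows that $\B_\Omega$ differentiates $L(\log L)^{D+1}$. Applying \eqref{e.main} to $f\chi_{\{|f|>\lambda\}}$ and integrating in $\lambda$, we get for $1<p\le2$
\[
\|M_\Omega f\|_p^p\lesssim\|f\|_p^p\int_1^\infty t^{-p}\log^{D+1}(e+t)\,dt\lesssim(p-1)^{-D-2}\|f\|_p^p.
\]
Under the additional hypothesis, Lemma \ref{l.nec}(i) gives $|\{M_\Omega\chi_B>\alpha\}|\gtrsim\alpha^{-1}\log^{D+1}(1/\alpha)$ for $0<\alpha\le\frac12$. This is the lower bound for $C_\Omega(\alpha)$, and it implies $\|M_\Omega\chi_B\|_p^p\gtrsim(p-1)^{-D-2}$. Since $(p-1)^{1/p}\approx p-1$, the assertion about norms follows. Exactness follows from Lemma \ref{l.nec}(ii).
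\end{proof}

\section{Proof of Theorem 2}

In this section $\Omega=\{2^{-k}:k\in K\}$, and we write $R,W$ for $R_K,W_K$. We use two elementary properties of these functions. First, taking unions of disjoint translates shows that $R(n+n')\ge R(n)+R(n')$. Second,
\begin{equation}\label{e.doub}
W(tN)\lesssim t^2W(N)\qquad(t,N\ge1).
\end{equation}
This is trivial for $N<2$. For $N\ge2$, split a set of size at most $tN$ into $O(t)$ pieces of size at most $N/2$, and note that each pair lies in the union of two pieces.

We treat the upper and lower bounds separately. The idea of the upper bound is that, at a typical point, a function of relative height $2^N$ oscillates at only about $N$ scales in each variable.

\begin{lem}[Upper bound]\label{l.up}
Let $N\ge1$ be an integer, and let $f$ be compactly supported with $0\le f\le2^N\eps$. Then
\[
\sum_{j-i\in K}\int\frac{(Q_i^{(1,0)}Q_j^{(0,1)}f)^2}{\eps+P_i^{(1,0)}P_j^{(0,1)}f}\lesssim W(N)\|f\|_1.
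\]
\end{lem}

\begin{proof}
We may restrict $i$ and $j$ to a finite interval $[i_0,i_1]$. We first claim that, if $s_i,t_j\in[0,1]$ and $\sum s_i\le17N$, then
\begin{equation}\label{e.comb}
\sum_{j-i\in K}s_it_j\lesssim\frac{W(N)}N\Big(\sum_is_i+\sum_jt_j\Big).
\end{equation}
Both sides are affine in $s$ and in $t$ separately, so it suffices to check extreme points. These are the indicators of sets $I,J$ with $n=\#I\le17N$, and we may assume $n\ge1$. Splitting $J$ into pieces of size at most $n$ bounds the left side by $(1+\#J/n)R(2n)$. By superadditivity and \eqref{e.doub}, $R(2n)/n\lesssim R(34N)/N\lesssim W(N)/N$. This proves \eqref{e.comb}.

Put $F=\eps+f$, $F_i=\E_i^xF$ and $F_{ij}=\E^y_jF_i$, where superscripts indicate the variable. By convexity and averaging over translates of the grid, it is enough to prove
\begin{equation}\label{e.dy}
\sum_{j-i\in K}\int\frac{(\Delta_j^y\Delta_i^xf)^2}{F_{ij}}\lesssim W(N)\|f\|_1.
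\end{equation}
Let $a_i=(\Delta_i^xf/F_i)^2\in[0,1]$ and $Z_i=\sum_{i_0\le i'<i}a_{i'}$. Note that $a_i$ and $Z_{i+1}$ are fixed by $\E_i^x$. By \eqref{e.s3},
\begin{equation}\label{e.a}
\sum_i\int a_iF=\sum_i\int\frac{(\Delta_i^xf)^2}{F_i}\lesssim N\|f\|_1.
\end{equation}
Write $\Delta_i^xf=w_i'+w_i''$, where $w_i'$ is the restriction to $\{Z_i\le16N\}$.

We first dispose of $w_i''$. Let $V_i=F_i^{1/2}e^{Z_i/16}$. Since $\frac12(\sqrt{1+s}+\sqrt{1-s})\le1-s^2/8$, we have
\[
\E_i^xV_{i+1}\le V_ie^{-a_i/16}\le V_i(1-a_i/32).
\]
The functions $V_i-\sqrt\eps$ are nonnegative and integrable, so telescoping gives
\[
\sum_i\int a_iV_i\le32\int(V_{i_0}-\sqrt\eps)\le16\,\eps^{-1/2}\|f\|_1.
\]
On $\{Z_i>16N\}$ we have $F_i\le(2^{N+1}\eps)^{1/2}e^{-N}V_i\le\sqrt\eps\,V_i$. Hence $\sum_i\int(w_i'')^2/F_i\le16\|f\|_1$. By \eqref{e.s3} in the variable $y$, the functions $w_i''$ contribute $O(N\|f\|_1)$ to \eqref{e.dy}.

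Now let $b_{ij}=\Delta_j^yF_i/F_{ij}\in[-1,1]$, and write $\Delta_j^yw_i'=X_{ij}+b_{ij}\E_j^yw_i'$. By \eqref{e.s1} and \eqref{e.a},
\[
\sum_{i,j}\int\frac{X_{ij}^2}{F_{ij}}\le\sum_i\int\frac{(w_i')^2}{F_i}\lesssim N\|f\|_1.
\]
For the remaining term put $s_i=a_i\chi_{\{Z_i\le16N\}}$ and $t_j=\max_ib_{ij}^2$. Then $\sum s_i\le17N$ at every point. The function $b_{ij}^2$ is fixed by both $\E_i^x$ and $\E_j^y$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{e.Y}
\int\frac{b_{ij}^2(\E_j^yw_i')^2}{F_{ij}}\le\int b_{ij}^2\,\frac{(w_i')^2}{F_i}=\int b_{ij}^2s_iF\le\int s_it_jF.
\end{equation}
For fixed $j$ and $y$, the sequence $(b_{ij})_i$ consists of the dyadic conditional expectations of $\Delta_j^yf/\E_j^yF$ with respect to the measure $\E_j^yF\,dx$. Doob's inequality and \eqref{e.s3} therefore give
\begin{equation}\label{e.t}
\sum_j\int t_jF=\sum_j\int t_j\,\E_j^yF\le4\sum_j\int\frac{(\Delta_j^yf)^2}{\E_j^yF}\lesssim N\|f\|_1.
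\end{equation}
Sum \eqref{e.Y} over $j-i\in K$, apply \eqref{e.comb} at each point, and use \eqref{e.a} and \eqref{e.t}. The result is $O(W(N)\|f\|_1)$, which proves \eqref{e.dy}.
\end{proof}

Discs do not detect the additive structure of $K$. For the lower bound we test on Bohr sets instead.

\begin{lem}[Lower bound]\label{l.low}
Let $N\ge2$, and let $r$ be the least integer such that $\delta\coloneqq2^{-r}\le1/(12N^2)$. Let $S\subset\Z$ have at most $N$ elements, and let $\Pi$ be a nonempty set of pairs $(a,b)\in S\times S$ with $b-a\in K$. Assume that $|b-b'|\ge r$ whenever $(a,b)$ and $(a',b')$ are distinct pairs of $\Pi$ with the same difference. Then, with an absolute constant $c>0$,
\[
C_\Omega(\alpha)\ge\frac{c\,(\#\Pi-4)}{4\alpha}\qquad\text{for }0<\alpha\le c\,\delta^{2N}.
\]
\end{lem}

\begin{proof}
After a translation, $S$ consists of nonnegative integers. Let $\|\cdot\|$ denote the distance to $\Z$, and consider the $\Z^2$-periodic set
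\[
H=\{(x,y):\|2^sx\|\le\delta\text{ and }\|2^sy\|\le\delta\text{ for all }s\in S\}.
\]
Its density $h$ is at least $\delta^{2N}$. To see this, partition $\mathbb T^{2\#S}$ into cubes of side $\delta$. The preimage in $\mathbb T^2$ of one of them under $(x,y)\mapsto(2^sx,2^sy)_{s\in S}$ has measure at least $\delta^{2N}$, and a translate of this preimage lies in $H$.

Put $L=2^{\max S}$. For $\pi=(a,b)\in\Pi$ let $\theta=2^{a-b}\in\Omega$, and define
\[
\ell_\pi(x,y)=2^by-2^ax,\qquad G_\pi=\{\|\ell_\pi\|\le3\delta\},
\]
\[
\Gamma_\pi=\{s(1,\theta)+t(0,1):0\le s\le L,\ |t|\le2^{-b}\delta\}.
\]
Let $g_\pi(z)$ be the density of $H$ in $z+\Gamma_\pi$. This function is periodic and has mean $h$. It is constant in the direction $(1,\theta)$, because $L(1,\theta)\in\Z^2$. It vanishes outside $G_\pi$, because $\ell_\pi(1,\theta)=0$.

Order $\Pi$ so that $b$ is nondecreasing, and let $\pi'=(a',b')$ come after $\pi$. Then $\ell_{\pi'}$ changes by a nonzero integer along one of the sides of $\Gamma_\pi$. This is the side $L(1,\theta)$ if $b'-a'\ne b-a$, and otherwise it is the vertical side, since then $b'\ge b+r$. Thus $G_{\pi'}$ has density exactly $6\delta$ in every translate of $\Gamma_\pi$, and Fubini's theorem gives $\int_{\mathbb T^2}g_\pi\chi_{G_{\pi'}}=6\delta h$. Remove from each $G_\pi$ all the later sets $G_{\pi'}$. The resulting sets are disjoint, and the integral of $g_\pi$ over its own set is at least $h(1-6\delta N^2)\ge h/2$. Hence $g=\max_\pi g_\pi$ satisfies
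\[
\int_{\mathbb T^2}g\ge\frac h2\,\#\Pi.
\]

Let $Y$ be a large integer, and put $E=H\cap([0,L]\times[-2Y,2Y])$, so that $|E|=4YLh$. Suppose that $z=(x,y)$ satisfies $L\le x\le Y-1$ and $|y|\le Y$. The density of $E$ in the parallelogram
\[
\{z+s(1,\theta)+t(0,1):-x\le s\le0,\ |t|\le2^{-b}\delta\}
\]
is $Lg_\pi(z)/x$. This parallelogram lies in a rectangle of $\B_\Omega$ of comparable area. So $M_\Omega\chi_E(z)\ge cLg(z)/x$ with an absolute constant $c>0$. For large $Y$, the set $\{M_\Omega\chi_E>\alpha\}$ therefore contains every $z$ with $|y|\le Y$ and $L\le x<cLg(z)/\alpha$. By periodicity, and since $\alpha\le ch$, its measure is at least
\[
2Y\int_{\mathbb T^2}\Big(\frac{cLg}\alpha-L-1\Big)\ge2YL\,\frac{ch}\alpha\Big(\frac{\#\Pi}2-2\Big).
\]
Dividing by $|E|$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.arith}]
Given a finite subset of $\Omega$, make its elements the children of the root $0$, with $k(2^{-k})=k$. This is an admissible tree of depth $1$, and Lemma \ref{l.up} gives \eqref{e.hyp} with $G=W$. Lemma \ref{l.suff} now yields \eqref{e.arith}, and with it the upper bound in \eqref{e.arith2}.

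For the lower bound put $n=\log(1/\alpha)$ and $N=\lfloor c'n/\log n\rfloor$, where $c'>0$ is so small that $\alpha\le c\,\delta^{2N}$ in Lemma \ref{l.low}. Take a set $S$ that attains $R(N)$. Keeping the pairs whose $b$ lies in the most popular residue class modulo $r$, we get a set $\Pi$ with $\#\Pi\ge R(N)/r$ to which the lemma applies, unless $R(N)=0$. In either case $\alpha C_\Omega(\alpha)\gtrsim R(N)/r-4$. Lemma \ref{l.nec}(i) with $\nu=1$ also gives $\alpha C_\Omega(\alpha)\gtrsim n$. Since $r\lesssim\log n$, these two bounds and \eqref{e.doub} imply
\[
\alpha C_\Omega(\alpha)\gtrsim\frac{W(N)}{\log n}\gtrsim\frac{W(n)}{\log^3n}.\qedhere
\]
\end{proof}

\section{Further results and future directions}

For rectangles parallel to the axes, Stokolos \cite{Sto88} showed that a translation invariant basis in the plane differentiates either $L^1$ or exactly $L\log L$. Theorem \ref{t.arith} shows that the bases $\B_\Omega$ have a much wider range of behavior. We start with a case in which \eqref{e.arith} is exactly sharp.

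\begin{cor}\label{c.double}
If $\Omega=\{2^{-2^n}:n\ge0\}$, then $\B_\Omega$ differentiates exactly $L\log L\log\log L$, and $C_\Omega(\alpha)\approx\frac1\alpha\log\frac1\alpha\log\log\frac1\alpha$ for small $\alpha$.
\end{cor}

\begin{proof}
We claim that a set $S$ of $N$ integers contains at most $N\log_2N$ pairs whose difference is a power of $2$. For $N\ge2$ we may translate $S$ and divide it by $2$ until both parities occur. Let the parity classes have sizes $N_0\le N_1$. At most $2N_0$ pairs join the two classes, since such pairs have difference $1$. The claim follows by induction from the inequality $N_0\log_2N_0+N_1\log_2N_1+2N_0\le N\log_2N$.

Theorem \ref{t.arith} now gives the upper bounds. Since $\Omega$ contains $\gtrsim\log n$ points at mutual distance at least $2^{-n}$, Lemma \ref{l.nec} gives the rest.
\end{proof}

The same class has recently appeared as the sharp endpoint for a family of axis-parallel boxes in $\R^3$, in work of Martikainen \cite{Mar}.

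\begin{cor}\label{c.exp}
Let $\Omega=\{2^{-k}:k\in K\}$, and put
\[
\gamma(K)\coloneqq\limsup_{N\to\infty}\frac{\log W_K(N)}{\log N}\in[1,2].
\]
Then $\B_\Omega$ differentiates $L(\log L)^s$ for $s>\gamma(K)$, and does not for $0\le s<\gamma(K)$. If $K$ contains arbitrarily long arithmetic progressions, then $\gamma(K)=2$. Every number in $[1,2]$ equals $\gamma(K)$ for some infinite set $K$.
\end{cor}

Thus a sequence of slopes may tend to zero as fast as we please and still differentiate fewer functions than the sequence in Corollary \ref{c.double}.

\begin{proof}
The first assertion follows from Theorem \ref{t.arith} and Lemma \ref{l.nec}(ii). If $K$ contains $k+dm$ for all $|m|\le n$, then the union of $\{0,d,\dots,nd\}$ and its translate by $k$ shows that $R_K(2n+2)\ge(n+1)^2$. This proves the second assertion. The value $1$ occurs in Corollary \ref{c.double}, so let $1<\gamma<2$.

For large $M$, form a random bipartite graph with $M$ vertices on each side and edge probability $M^{\gamma-2}$. If $C=C(\gamma)$ is large, the probability that some $m$ vertices span at least $Cm^\gamma$ edges is at most
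\[
\Big(\frac{2eM}m\Big)^m\Big(\frac eC\Big(\frac mM\Big)^{2-\gamma}\Big)^{Cm}\le10^{-m}\qquad(1\le m\le2M).
\]
So there is such a graph with at least $M^\gamma/2$ edges in which any $m$ vertices span at most $Cm^\gamma$ edges. Let $\mathcal G$ be the disjoint union of these graphs as $M$ runs over the large powers of $2$; it has the latter property as well. Number its vertices $1,2,\dots$, one graph after another, and put
\[
t_i=2^{2^i},\qquad K=\{t_j-t_i:i<j,\ ij\text{ is an edge of }\mathcal G\}.
\]
Then $R_K(2M)\ge M^\gamma/2$ for these $M$. It remains to show that $R_K(N)\lesssim N^\gamma\log N$.

Let $\#S\le N$, and label each pair in $S$ with difference in $K$ by the corresponding edge of $\mathcal G$. Only $O(\log N)$ edges of $\mathcal G$ have an endpoint with $t_i\le2N$, and each labels at most $N$ pairs. Discard these pairs. The numbers $t_i>2N$ satisfy no nontrivial integer relation $\sum c_it_i=0$ with $\sum|c_i|\le2N$. Associate to the label $ij$ the vector $\mathbf e_j-\mathbf e_i$, where the $\mathbf e_i$ are a basis of a free abelian group. It follows that the signed sum of these vectors around any simple cycle of remaining pairs is zero. Hence $S$ can be embedded in this group so that each remaining pair has its associated vector as its difference.

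The vectors that occur span a space of dimension less than $N$, so the labels that occur form a graph with at most $2N$ vertices. Every subgraph of it has a vertex of degree $O(N^{\gamma-1})$, and so it is a union of $O(N^{\gamma-1})$ forests. The vectors of a single forest are linearly independent. Mapping them to widely separated powers of $2$, in each coset of the lattice they generate, we see from the proof of Corollary \ref{c.double} that they label at most $N\log_2N$ pairs. This gives the required bound.
\end{proof}

\begin{remark}
Let $\mathcal D$ be the maximal operator over centered line segments with slopes $2^{-k}$, $k\ge1$. On nonnegative lower semicontinuous functions it is dominated by $M_{\Omega_1}$, and so it is of weak type $L(\log L)^2$. Testing on a disc only rules out classes larger than $L\log L$. Nevertheless, $\mathcal D$ is not of weak type $L(\log L)^s$ for any $s<2$. Indeed, when the pairs in $\Pi$ have distinct differences, the proof of Lemma \ref{l.low} works with $t=0$ throughout and applies to $\mathcal D$. Taking $\Pi=\{1,\dots,n\}\times\{2n,3n,\dots,(n+1)n\}$, we find for each small $\alpha$ a set $E$ with
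\[
|\{\mathcal D\chi_E>\alpha\}|\gtrsim\frac1\alpha\Big(\frac{\log(1/\alpha)}{\log\log(1/\alpha)}\Big)^2|E|.
\]
\end{remark}

We close with two questions. The first concerns the gap left in \eqref{e.arith2}.

\begin{problem}
Determine the exact order of $C_\Omega(\alpha)$ for every set $\Omega=\{2^{-k}:k\in K\}$. Does the halo conjecture hold for all of these bases?
\end{problem}

Lemma \ref{l.square} and its consequences \eqref{e.s4} and \eqref{e.s5} hold in every dimension, but our reduction to a tree of directions is planar.

\begin{problem}
Find the endpoint classes for the lacunary sets of directions in $\R^n$, $n\ge3$, considered in \cite{NSW} and \cite{Car}.
\end{problem}

\end{document}
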